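\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\AC}{\operatorname{AC}}
\newcommand{\SG}{\operatorname{SG}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theoremx}{Theorem}
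\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}

\title[Dixmier's problem on spectra]{Dixmier's problem on spectra: singular states and continuum many Mackey Borel structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A problem going back to Dixmier asks whether all separable $\rC^*$-algebras that are not of type I have Borel isomorphic spectra. We show that there are continuum many simple, separable, exact $\rC^*$-algebras with a unique trace whose spectra are pairwise incomparable under Borel reducibility. To do this, we split the pure states of a reduced crossed product by a free group into a regular part and a singular part, relative to a weak-$*$ closed convex set of states. Singular states extend almost equivariantly to a nuclear algebra, where they cannot support an action with spectral gap. We also show that the unitary dual of the free group on two generators does not reduce to the spectrum of any separable exact $\rC^*$-algebra. In particular, it is isomorphic neither to the dual of an amenable group nor to its own tempered dual.
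\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the space of irreducible representations of a separable $\rC^*$-algebra. We begin with the classical picture.

Let $\fT$ be a separable $\rC^*$-algebra and let $P(\fT)$ be the Polish space of its pure states. Write $\phi\sim\psi$ when two pure states have unitarily equivalent GNS representations. The \emph{spectrum} $\widehat\fT$ is the quotient $P(\fT)/\!\sim$, and the Borel structure that it inherits is named after Mackey \cite{dixmier},\cite{pedersen}. For a countable group $G$, the spectra of $\rC^*(G)$ and of $\rC^*_r(G)$ are the \emph{unitary dual} and the \emph{tempered dual} of $G$. By Glimm's theorem \cite{glimm}, $\widehat\fT$ is a standard Borel space precisely when $\fT$ is of type I. In that case it is determined by its cardinality.

For the remaining algebras, spectra are compared as follows. We say that $\widehat\fS$ \emph{reduces} to $\widehat\fT$, and write $\widehat\fS\preceq\widehat\fT$, if there is a Borel map $F:P(\fS)\to P(\fT)$ such that
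\[
\phi\sim\psi \quad\Longleftrightarrow\quad F(\phi)\sim F(\psi).
\]
Two spectra are \emph{Borel isomorphic} if there is a bijection between them which, together with its inverse, lifts to a Borel map. This is the standard meaning in the descriptive set theory of the subject \cite{thomas}; we do not consider isomorphisms of the bare quotient $\sigma$-algebras that have no lifting. Isomorphic spectra reduce to one another.

Dixmier's problem, which dates from the 1960s, asks whether all non-standard spectra are isomorphic; see \cite{elliott},\cite{farah},\cite{thomas} for its history. There is substantial evidence in favour. Elliott \cite{elliott} obtained an affirmative answer for AF algebras, and Thomas \cite{thomas} did so for the duals of amenable groups. Moreover, no non-standard spectrum is classifiable by countable structures \cite{KLP},\cite{farah}, so that this test cannot tell any two of them apart. On the other hand, Thomas showed that the dual of the free group $\bF_2$ is of maximal complexity among duals of countable groups, and raised the problem of separating it from the amenable case. Our goal is to answer these questions, and to show that the number of non-standard spectra is as large as it can be.

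The difficulty lies in finding upper bounds. It is easy to embed a complicated orbit equivalence relation into the spectrum of a crossed product, but such an algebra has a vast supply of other irreducible representations, which must also be controlled. We control them using the non-commutative measure theory of Clou\^atre and Timko \cite{CT}. These authors split the dual of a $\rC^*$-algebra into an absolutely continuous part and a singular part relative to a convex set $\Delta$ of states. Following Rainwater \cite{rainwater}, they showed that singularity holds uniformly over $\Delta$ when $\Delta$ is weak-$*$ closed. We apply this to the states that factor through the conditional expectation of a crossed product. Uniform singularity then forces certain vectors to escape to the boundary of the group.

The paper is organized as follows.

Section \ref{S:prelim} gathers preliminaries. Given a measure preserving action of a group $\Gamma$ on a probability space $(X,\mu)$, an \emph{invariant field of pure states} is a Borel family $(\phi_x)_{x\in X}$ in $P(\fT)$ with $\phi_{\gamma x}\sim\phi_x$. It is \emph{trivial} if almost all of its members are equivalent.

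In Section \ref{S:nuclear}, we treat nuclear algebras (Corollary \ref{C:nuclear}).

\begin{theoremx}\label{T:A}
Over an action with spectral gap, every invariant field of pure states on a separable nuclear $\rC^*$-algebra is trivial.
\end{theoremx}

This already gives a negative answer to Dixmier's problem. We do not know of a reference for it, although the proof is short and may well have been found independently. Our main contributions are the next three theorems, which distinguish non-nuclear algebras from each other.

Section \ref{S:cross} is the core of the paper. Let $\Lambda$ be a free group of finite rank acting on a compact metrizable space $Y$. A pure state of $\rC(Y)\rtimes_r\Lambda$ is \emph{regular} if it is a vector state of the representation on $\ell^2(\Lambda)$ induced from a point of $Y$. The following is Theorem \ref{T:dich}.

\begin{theoremx}\label{T:B}
Over an action with spectral gap, an invariant field of pure states on $\rC(Y)\rtimes_r\Lambda$ is either trivial or almost everywhere regular.
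\end{theoremx}

Thus, rigidity theorems for orbit equivalence relations can be transferred to spectra. We carry this out for profinite actions in Section \ref{S:Ex} (Theorem \ref{T:continuum}), in the spirit of the results of Adams--Kechris \cite{AK}, Hjorth \cite{hjorth} and Ioana \cite{ioana} on countable Borel equivalence relations.

\begin{theoremx}\label{T:C}
There is a family of continuum many simple, separable, unital, exact $\rC^*$-algebras, each with a unique tracial state, such that the spectrum of no member reduces to the spectrum of another. In particular, these spectra are pairwise non-isomorphic.
\end{theoremx}

Theorem \ref{T:B} also shows that the tempered dual of $\bF_2$ obeys the conclusion of Theorem \ref{T:A}. Our methods therefore leave the following undecided.

\begin{question}
Does the tempered dual of $\bF_2$ reduce to the spectrum of a separable nuclear $\rC^*$-algebra?
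\end{question}

Finally, in Section \ref{S:exact} we show that exact algebras never attain the maximal complexity (Corollary \ref{C:exact}).

\begin{theoremx}\label{T:D}
The unitary dual of $\bF_2$ does not reduce to the spectrum of any separable exact $\rC^*$-algebra.
\end{theoremx}

\section{Preliminaries on pure states}\label{S:prelim}

\subsection{Equivalence and singularity}
Passing to the unitization preserves nuclearity and exactness, and extending pure states to it is a reduction. Accordingly, all $\rC^*$-algebras will be unital. The symbol $\otimes$ denotes the minimal tensor product.

Given a state $\phi$ on $\fT$, we let $\pi_\phi$ be its GNS representation and $\fs_\phi\in\fT^{**}$ its support projection. For a unitary $u\in\fT$, we put $u\cdot\phi=\phi(u^*\,\cdot\,u)$. We use the following standard facts \cite{dixmier},\cite{pedersen}.
\begin{enumerate}[{\rm (P1)}]
\item Two pure states satisfy $\phi\sim\psi$ if and only if $\psi=u\cdot\phi$ for some unitary $u$. When $\fT$ is separable, the relation $\sim$ is Borel.
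\item If $\pi_\phi$ and $\pi_\psi$ are disjoint, then $\fs_\phi\fs_\psi=0$. If $\fs_\phi\fs_\psi=0$, then $\|\phi-\psi\|=2$.
\item Let $\phi,\psi$ be the states defined by unit vectors $\xi,\eta$ in some representation, and let $p,q$ be the projections onto $\bC\xi,\bC\eta$. Then,
\[
\|\phi-\psi\|\leq\|p-q\|_1=2\sqrt{1-|\langle\xi,\eta\rangle|^2},
\]
with equality if the representation is irreducible.
\end{enumerate}

Let $\Delta$ be a weak-$*$ closed convex set of states. By \cite[Theorem 3.5]{CT}, there is a decomposition $\fT^*=\AC(\Delta)\oplus\SG(\Delta)$ into an absolutely continuous part and a singular part. A state $\phi$ lies in $\SG(\Delta)$ when $\fs_\phi\fs_\delta=0$ for every $\delta\in\Delta$. The property of the singular part that we need comes from the proof of \cite[Theorem 3.7]{CT}, and we recall the argument.

\begin{lemma}\label{L:rainwater}
Let $\phi\in\SG(\Delta)$ be a state and let $\eps>0$. Then, there is a positive contraction $a\in\fT$ such that $\phi(a)>1-\eps$ and $\sup_{\delta\in\Delta}\delta(a)<\eps$.
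\end{lemma}
\begin{proof}
For a positive contraction $a\in\fT$ and $\delta\in\Delta$, put $f(a,\delta)=\phi(I-a)+\delta(a)$. Approximating $\fs_\phi$ by means of Kaplansky's density theorem, we find $\inf_a f(a,\delta)=0$ for each $\delta$. The function $f$ is affine in each variable, and is continuous in $\delta$ on the compact set $\Delta$. The minimax theorem \cite[Theorem 9.4.2]{rudin} gives $\inf_a\sup_\delta f(a,\delta)=0$.
\end{proof}

\subsection{Fields of states}\label{SS:fields}
Let $\fT$ be separable and let $(X,\mu)$ be a standard probability space. A \emph{field} on $\fT$ is a bounded weak-$*$ Borel map $x\mapsto\phi_x\in\fT^*$, considered up to null sets. It defines a functional
\[
F\mapsto\int_X\phi_x(F(x))\,d\mu(x),\quad F\in L^\infty(X,\mu)\otimes\fT,
\]
whose norm is $\int_X\|\phi_x\|\,d\mu$. Conversely, by separability and the Radon--Nikodym theorem, every state on $L^\infty(X,\mu)\otimes\fT$ that restricts to $\mu$ on $L^\infty(X,\mu)$ arises in this way from a unique field of states.

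Next, let $\Gamma$ be a group with a finite generating set $\Sigma$, acting on $X$ by measure preserving Borel maps. The action has \emph{spectral gap} if there is $\kappa>0$ such that
\begin{equation}\label{Eq:gap}
\iint\|f(x)-f(x')\|^2\,d\mu(x)d\mu(x')\leq\kappa\sum_{s\in\Sigma}\int\|f(sx)-f(x)\|^2\,d\mu(x)
\end{equation}
for every bounded Borel function $f:X\to\bC$. The same inequality then holds for functions with values in a finite-dimensional Hilbert space, and the action is ergodic.

\begin{definition}
A field $(\phi_x)$ of pure states is \emph{invariant} if $\phi_{\gamma x}\sim\phi_x$ for every $\gamma\in\Gamma$ and almost every $x$. It is \emph{trivial} if almost all $\phi_x$ lie in one equivalence class.

A field $(\psi_x)$ of arbitrary states is \emph{coherent} if, for every $s\in\Sigma$ and $\eps>0$, there is a Borel map $U_s$ from $X$ to the unitary group of $\fT$, with finite range, such that
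\begin{equation}\label{Eq:coherent}
\int_X\|\psi_{sx}-U_s(x)\cdot\psi_x\|\,d\mu(x)<\eps.
\end{equation}
\end{definition}

\begin{lemma}\label{L:coherent}
Invariant fields of pure states are coherent.
\end{lemma}
\begin{proof}
Let $(u_i)$ be a dense sequence of unitaries. By (P1), for almost every $x$ there is a least index $i(x)$ with $\|\phi_{sx}-u_{i(x)}\cdot\phi_x\|<\eps/2$. This index is a Borel function of $x$, because the norm is weak-$*$ lower semicontinuous. Put $U_s(x)=u_{i(x)}$ if $i(x)\leq n$, and $U_s(x)=I$ otherwise. Then \eqref{Eq:coherent} holds when $n$ is large.
\end{proof}

\section{Nuclear algebras: rigidity of invariant fields}\label{S:nuclear}

Spectral gap is a familiar obstruction to reducibility to hyperfinite relations \cite{HK}. To bring it to bear on spectra, we need to move equivalent states close together in norm. The next lemma is an elementary substitute for the amenability of nuclear $\rC^*$-algebras \cite{haagerup83}.

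\begin{lemma}\label{L:average}
Let $\iota:\fT\to\fN$ be a unital $*$-homomorphism, and let $\alpha:\fT\to\bM_k$ and $\beta:\bM_k\to\fN$ be unital completely positive maps. Then, there are columns $V_1,\ldots,V_k\in\bM_{k,1}(\fN)$ with $\sum_jV_j^*V_j=I$ such that the map
\[
\Theta:\bM_k(\fN)\to\fN,\qquad\Theta(y)=\sum_{j=1}^kV_j^*yV_j
\]
satisfies
\[
\|\iota(u)^*\Theta(y)\iota(u)-\Theta(y)\|\leq5\|y\|\,\|\beta(\alpha(u))-\iota(u)\|^{1/2}
\]
for every unitary $u\in\fT$ and every $y\in\bM_k(\fN)$.
\end{lemma}
\begin{proof}
The matrix $[\beta(e_{ij})]\in\bM_k(\fN)$ is positive. Let $V_j$ be the $j$-th column of its square root, so that $V_i^*V_j=\beta(e_{ij})$. Put $V=\sum_je_j\otimes V_j$. Then $V^*V=I$, and
\[
V^*(c\otimes I)V=\beta(c),\qquad V^*(I\otimes y)V=\Theta(y)
\]
for $c\in\bM_k$ and $y\in\bM_k(\fN)$.

Fix $u$, and put $w=\iota(u)$, $c=\alpha(u)$ and $\eta=\|\beta(c)-w\|$. Since $\beta(c^*c)\leq I$, we have
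\[
\|Vw-(c\otimes I)V\|^2\leq\|2I-w^*\beta(c)-\beta(c)^*w\|\leq2\eta.
\]
The Schwarz inequality gives
\[
\|((I-c^*c)\otimes I)V\|^2\leq\|I-\beta(c^*c)\|\leq\|I-\beta(c)^*\beta(c)\|\leq2\eta.
\]
By the first estimate, $w^*\Theta(y)w$ is within $2\sqrt{2\eta}\,\|y\|$ of $V^*(c^*c\otimes y)V$. By the second, the latter is within $\sqrt{2\eta}\,\|y\|$ of $\Theta(y)$. It remains to note that $3\sqrt2<5$.
\end{proof}

Next, we extend \eqref{Eq:gap} to fields of states. Recall the Powers--St\o rmer inequality \cite{PS}: density operators $\rho$ and $\sigma$ satisfy
\begin{equation}\label{Eq:PS}
\|\rho^{1/2}-\sigma^{1/2}\|_2^2\leq\|\rho-\sigma\|_1\leq2\|\rho^{1/2}-\sigma^{1/2}\|_2.
\end{equation}

\begin{lemma}\label{L:poincare}
Assume that \eqref{Eq:gap} holds. Let $(\omega_x)$ be a field of states on a separable nuclear $\rC^*$-algebra $\fN$. Then,
\[
\iint\|\omega_x-\omega_{x'}\|^2\,d\mu\,d\mu\leq4\kappa\sum_{s\in\Sigma}\int\|\omega_{sx}-\omega_x\|\,d\mu.
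\]
\end{lemma}
\begin{proof}
Choose unital completely positive maps $\alpha_n:\fN\to\bM_{k_n}$ and $\beta_n:\bM_{k_n}\to\fN$ such that $\beta_n\circ\alpha_n\to\id$ pointwise. Apply \eqref{Eq:gap} to the square root of the density matrix of $\omega_x\circ\beta_n$. By \eqref{Eq:PS},
\[
\iint\|(\omega_x-\omega_{x'})\circ\beta_n\|^2\,d\mu\,d\mu\leq4\kappa\sum_{s\in\Sigma}\int\|\omega_{sx}-\omega_x\|\,d\mu.
\]
Every $\theta\in\fN^*$ is the weak-$*$ limit of $\theta\circ\beta_n\circ\alpha_n$, so that $\|\theta\|\leq\liminf_n\|\theta\circ\beta_n\|$. Fatou's lemma completes the proof.
\end{proof}

We state the main result of this section for subalgebras of nuclear algebras, as this is the form needed later.

\begin{theorem}\label{T:nuclear}
Assume that the action of $\Gamma$ on $(X,\mu)$ has spectral gap. Let $\fN$ be a separable nuclear $\rC^*$-algebra, let $\fT\subset\fN$ be a unital $\rC^*$-subalgebra and let $(\phi_x)$ be an invariant field of pure states on $\fT$. If $(\phi_x)$ extends to a coherent field $(\psi_x)$ of states on $\fN$, then $(\phi_x)$ is trivial.
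\end{theorem}
\begin{proof}
Choose $\eps>0$ with $2\kappa|\Sigma|\eps<1$, and choose maps $U_s$ satisfying \eqref{Eq:coherent}. They take only finitely many values. By nuclearity and Lemma \ref{L:average}, there is a map $\Theta:\bM_k(\fN)\to\fN$ of the form described there such that
\[
\|(u\cdot\psi)\circ\Theta-\psi\circ\Theta\|\leq\eps
\]
for each of these values $u$ and every state $\psi$. Put $\omega_x=\psi_x\circ\Theta$. Then $\int\|\omega_{sx}-\omega_x\|\,d\mu\leq2\eps$ for $s\in\Sigma$. Applying Lemma \ref{L:poincare} to $\bM_k(\fN)$, we find
\[
\iint\|\omega_x-\omega_{x'}\|^2\,d\mu\,d\mu\leq8\kappa|\Sigma|\eps<4.
\]
Hence, there are a point $x'$ and a set $X_0$ of positive measure such that $\|\omega_x-\omega_{x'}\|<2$ for $x\in X_0$.

Fix $x\in X_0$. The state $\omega_x$ is a finite sum of positive vector functionals of $\id\otimes\pi_{\psi_x}$, and similarly for $\omega_{x'}$. By (P2), the representations $\pi_{\psi_x}$ and $\pi_{\psi_{x'}}$ are not disjoint. Choose a non-zero projection $e\in\pi_{\psi_x}(\fN)'$ such that $e\pi_{\psi_x}$ is equivalent to a subrepresentation of $\pi_{\psi_{x'}}$. If $\xi$ is the cyclic vector of $\psi_x$, then $e\xi\neq0$, and the functional defined by $e\xi$ is dominated by $\psi_x$. Its restriction to $\fT$ is therefore a non-zero multiple of the pure state $\phi_x$. We conclude that $\pi_{\phi_x}$ is equivalent to a subrepresentation of $\pi_{\psi_{x'}}|_\fT$.

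A representation on a separable Hilbert space contains only countably many inequivalent irreducible subrepresentations. Hence, some equivalence class contains $\phi_x$ for a set of $x$ of positive measure. This set is invariant, so it is conull by ergodicity.
\end{proof}

Taking $\fT=\fN$ and using Lemma \ref{L:coherent}, we obtain Theorem \ref{T:A}.

\begin{corollary}\label{C:nuclear}
Over an action with spectral gap, every invariant field of pure states on a separable nuclear $\rC^*$-algebra is trivial.
\end{corollary}

\section{Crossed products by free groups: regular and singular states}\label{S:cross}

Throughout this section, $\Lambda$ is a free group of finite rank at least two, with word length $|\cdot|$. Suppose that $\Lambda$ acts on a $\rC^*$-algebra $\fC$. We denote by $u_g$ the canonical unitaries of $\fC\rtimes_r\Lambda$, and by $E$ the conditional expectation onto $\fC$. The set
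\[
\Delta=\{\nu\circ E:\nu\text{ a state on }\fC\}
\]
is convex and weak-$*$ closed, and $\sup_{\delta\in\Delta}\delta(a)=\|E(a)\|$ for $a\geq0$. Guided by Lemma \ref{L:rainwater}, we call a state $\Phi$ on $\fC\rtimes_r\Lambda$ \emph{uniformly singular} if, for every $\eps>0$, there is a positive contraction $a\in\fC\rtimes_r\Lambda$ with
\begin{equation}\label{Eq:unifsing}
\Phi(a)>1-\eps\quad\text{and}\quad\|E(a)\|<\eps.
\end{equation}
By that lemma, every state in $\SG(\Delta)$ has this property.

\subsection{Decomposition of the pure states}
Let $\fC=\rC(Y)$ for a compact metrizable space $Y$. For $y\in Y$, let $\chi_y$ be the state $a\mapsto E(a)(y)$. Its GNS representation $\pi_y$ acts on $\ell^2(\Lambda)$ by
\[
\pi_y(f)e_g=f(gy)e_g,\qquad\pi_y(u_h)e_g=e_{hg}.
\]

\begin{lemma}\label{L:regular}
For a pure state $\phi$ on $\rC(Y)\rtimes_r\Lambda$, the following statements are equivalent.
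\begin{enumerate}[{\rm (i)}]
\item The state $\phi$ is a vector state of $\pi_y$ for some $y\in Y$.
\item We have $\|\phi-\chi_y\|<2$ for some $y\in Y$.
\item The state $\phi$ does not lie in $\SG(\Delta)$.
\end{enumerate}
The pure states with these properties, which we call \emph{regular}, form a Borel set that is a union of equivalence classes.
\end{lemma}
\begin{proof}
(i) $\Rightarrow$ (ii): A vector defining $\phi$ fails to be orthogonal to some $e_g$, and $e_g$ defines the state $\chi_{gy}$. Now use (P3).

(ii) $\Rightarrow$ (iii): This follows from (P2).

(iii) $\Rightarrow$ (i): By (P2), there is a probability measure $\nu$ on $Y$ such that $\pi_\phi$ is contained in the GNS representation of $\nu\circ E$, namely $\int^\oplus\pi_y\,d\nu(y)$. Thus $\phi=\int\omega_y\,d\nu(y)$, where $\omega_y$ is a positive vector functional of $\pi_y$. For every Borel set $Z\subset Y$, the functional $\int_Z\omega_y\,d\nu$ is dominated by $\phi$, and so it equals $(\int_Z\|\omega_y\|\,d\nu)\phi$. By separability, $\omega_y=\|\omega_y\|\phi$ for almost every $y$. Choose such a point $y$ with $\omega_y\neq0$.

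Property (i) depends only on the class of $\phi$. Since $Y$ is compact, the states within distance $2-1/n$ of some $\chi_y$ form a weak-$*$ closed set, so (ii) defines a Borel set.
\end{proof}

\subsection{Extension to the boundary}
Let $\ol\Lambda$ be the compactification of $\Lambda$ by infinite reduced words, on which $\Lambda$ acts by left translation. We view $\rC(\ol\Lambda)$ inside $\ell^\infty(\Lambda)$. We require the following known results.
\begin{enumerate}[{\rm (F1)}]
\item For $f\in\rC(\ol\Lambda)$ and $h\in\Lambda$, the function $g\mapsto f(gh)-f(g)$ lies in $c_0(\Lambda)$. The action of $\Lambda$ on $\ol\Lambda$ is amenable, so that $\rC(Y\times\ol\Lambda)\rtimes_r\Lambda$ is nuclear for every compact $\Lambda$-space $Y$ \cite[Chapters 4 and 5]{BO}.
\item For $t>0$, the function $e^{-t|g|}$ is positive definite \cite{haagerup79}. For $n\geq1$, the characteristic function of the words of length $n$ is a Herz--Schur multiplier of norm at most $2n$ \cite[Section 12.3]{BO}.
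\item In the standard form of a von Neumann algebra, with conjugation $J$, each normal state $\omega$ is represented by a unique vector $\zeta_\omega$ in the natural cone. We have $\|\zeta_\omega-\zeta_{\omega'}\|^2\leq\|\omega-\omega'\|$, and $\zeta_{w\cdot\omega}=wJwJ\zeta_\omega$ for unitary $w$ \cite{haagerup75}.
\item If a von Neumann algebra with a $\Lambda$-action acts standardly on $H$, then its crossed product acts standardly on $\ell^2(\Lambda;H)$. The conjugation satisfies $JP_gJ=P_{g^{-1}}$, where $P_g$ is the projection onto the $g$-th coordinate \cite{haagerup78}.
\end{enumerate}

The next result is our main tool. Its proof combines uniform singularity with the phenomenon discovered by Akemann and Ostrand \cite{AO}, used in the manner of Ozawa's work on solidity \cite{ozawa}. The new point is that the given state need not be normal for any regular representation.

\begin{theorem}\label{T:extension}
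Let $\Lambda$ act on a $\rC^*$-algebra $\fC$ and let $\Phi$ be a uniformly singular state on $\fC\rtimes_r\Lambda$. Then, $\Phi$ extends to a state $\Psi$ on $(\fC\otimes\rC(\ol\Lambda))\rtimes_r\Lambda$ such that
\[
\|w\cdot\Psi-\Psi\|\leq2\|w\cdot\Phi-\Phi\|^{1/2}
\]
for every unitary $w\in\fC\rtimes_r\Lambda$.
\end{theorem}
\begin{proof}
Put $\fS=\fC\rtimes_r\Lambda$. Let $\fC^{**}$ act standardly on $H$, and let $\fW\subset B(\ell^2(\Lambda;H))$ be the von Neumann crossed product of $\fC^{**}$ by $\Lambda$. Then $\fS$ is weak-$*$ dense in $\fW$. The elements of $\fC$ commute with each $P_g$, and $u_hP_gu_h^*=P_{hg}$. For $f\in\ell^\infty(\Lambda)$, put $M_f=\sum_gf(g)P_g$.

\emph{Step 1: approximation by normal states.} By (F2), there are unital completely positive maps $m_t$ on $\fS$ with $m_t(cu_g)=e^{-t|g|}cu_g$. They converge pointwise to the identity as $t\to0$. Also by (F2), the maps
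\[
Q_n(a)=\sum_{|g|=n}E(au_g^*)u_g,\quad a\in\fS
\]
have norm at most $2n$ for $n\geq1$. Hence $m_t=\sum_ne^{-tn}Q_n$, with convergence in operator norm.

Each functional $c\mapsto\Phi(cu_g)$ on $\fC$ extends normally to $\fC^{**}$, so each $\Phi\circ Q_n$ extends normally to $\fW$. Restriction from $\fW_*$ to $\fS^*$ is isometric, by Kaplansky's density theorem. Therefore, $\Phi_t=\Phi\circ m_t$ extends to a normal state on $\fW$. Let $\zeta_t$ be the vector in the natural cone that represents it.

\emph{Step 2: almost invariance.} Let $w\in\fS$ be unitary, and let $m_t=V^*\sigma(\cdot)V$ be a Stinespring representation. We have
\[
\|\sigma(w)V-Vw\|^2=\|2I-m_t(w)^*w-w^*m_t(w)\|\leq2\|m_t(w)-w\|.
\]
Thus $\|m_t(w^*aw)-w^*m_t(a)w\|\to0$ as $t\to0$, uniformly for $a$ in the unit ball of $\fS$. It follows that $\limsup_t\|w\cdot\Phi_t-\Phi_t\|\leq\|w\cdot\Phi-\Phi\|$. By (F3),
\begin{equation}\label{Eq:almost}
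\limsup_{t\to0}\|wJwJ\zeta_t-\zeta_t\|\leq\|w\cdot\Phi-\Phi\|^{1/2}.
\end{equation}

\emph{Step 3: escape to infinity.} Let $g\in\Lambda$ and $\eps>0$, and choose $a$ as in \eqref{Eq:unifsing}. Then $\|P_ga\|^2\leq\|P_gaP_g\|=\|E(a)\|<\eps$, so that
\[
\|P_g\zeta_t\|\leq\|P_ga\zeta_t\|+\|(I-a)\zeta_t\|\leq\eps^{1/2}+\Phi_t(I-a)^{1/2}.
\]
The right side is less than $2\eps^{1/2}$ for small $t$. Hence $\|P_g\zeta_t\|\to0$, and consequently
\begin{equation}\label{Eq:escape}
\lim_{t\to0}\|M_f\zeta_t\|=0,\quad f\in c_0(\Lambda).
\end{equation}

\emph{Step 4: the extension.} Consider the regular representation of $(\fC\otimes\rC(\ol\Lambda))\rtimes_r\Lambda$ induced from the representation $c\otimes f\mapsto f(e)c$ on $H$. It acts on $\ell^2(\Lambda;H)$, extends the inclusion $\fS\subset\fW$ and sends $f\in\rC(\ol\Lambda)$ to $M_f$. We suppress it from the notation. We claim that
\begin{equation}\label{Eq:commute}
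\lim_{t\to0}\|[T,JbJ]\zeta_t\|=0,\quad T\in(\fC\otimes\rC(\ol\Lambda))\rtimes_r\Lambda,\ b\in\fS.
\end{equation}
By density, it suffices to treat $T=M_fcu_k$ and $b=c'u_h$. Put $R=Ju_hJ$. By (F4), the operator $Jc'J$ commutes with $M_f$, while $RP_gR^*=P_{gh^{-1}}$. Thus $[M_f,R]=RM_{f'}$, where $f'(g)=f(gh^{-1})-f(g)$. By (F1), $f'\in c_0(\Lambda)$. Since $JbJ$ commutes with $\fW$, we obtain
\[
[T,JbJ]=Jc'J\,R\,M_{f'}cu_k=Jc'J\,R\,cu_kM_{f''},
\]
where $f''(g)=f'(kg)$. The claim now follows from \eqref{Eq:escape}.

Choose a sequence $t_n\to0$ and a free ultrafilter $\mathcal U$, and define
\[
\Psi(T)=\lim_{n\to\mathcal U}\langle T\zeta_{t_n},\zeta_{t_n}\rangle.
\]
This state extends $\Phi$. Let $w\in\fS$ be unitary. Applying \eqref{Eq:commute} to $w^*Tw$ and $b=w$, we find
\[
\Psi(w^*Tw)=\lim_{n\to\mathcal U}\langle T\,wJwJ\zeta_{t_n},wJwJ\zeta_{t_n}\rangle.
\]
Together with \eqref{Eq:almost}, this gives $|\Psi(w^*Tw)-\Psi(T)|\leq2\|T\|\,\|w\cdot\Phi-\Phi\|^{1/2}$.
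\end{proof}

The assumption of singularity cannot be dropped.

\begin{example}
Let $\fC=\bC$ and let $\Phi$ be the canonical trace on $\rC_r^*(\Lambda)$, so that $\Delta=\{\Phi\}$. Then $u_g\cdot\Phi=\Phi$ for every $g$. An extension as in Theorem \ref{T:extension} would restrict to an invariant probability measure on $\ol\Lambda$, and there is no such measure.
\qed
\end{example}

\subsection{The dichotomy}
We can now prove Theorem \ref{T:B}. We apply Theorem \ref{T:extension} to a whole field at once, which makes the resulting extensions measurable.

\begin{theorem}\label{T:dich}
Let $\Lambda$ act on a compact metrizable space $Y$ and put $\fT=\rC(Y)\rtimes_r\Lambda$. Assume that the action of $\Gamma$ on $(X,\mu)$ has spectral gap, and let $(\phi_x)$ be an invariant field of pure states on $\fT$. Then, either $(\phi_x)$ is trivial or almost every $\phi_x$ is regular.
\end{theorem}
\begin{proof}
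By Lemma \ref{L:regular} and ergodicity, the set of $x$ for which $\phi_x$ is regular is null or conull. Assume that it is null, so that $\phi_x\in\SG(\Delta)$ for almost every $x$. The algebra $\fN=\rC(Y\times\ol\Lambda)\rtimes_r\Lambda$ contains $\fT$, and it is separable and nuclear by (F1). In view of Theorem \ref{T:nuclear}, it suffices to extend $(\phi_x)$ to a coherent field on $\fN$.

Let $\fD$ be the reduced $\rC^*$-crossed product of $L^\infty(X,\mu)$ by $\Gamma$. Denote its conditional expectation by $E_X$ and its canonical unitaries by $v_\gamma$, so that $v_\gamma^*Fv_\gamma=F(\gamma\,\cdot)$. Let $\Lambda$ act on $\fC=\fD\otimes\rC(Y)$ through the second factor. Then,
\[
\fC\rtimes_r\Lambda=\fD\otimes\fT\quad\text{and}\quad(\fC\otimes\rC(\ol\Lambda))\rtimes_r\Lambda=\fD\otimes\fN.
\]
Let $\Phi$ be the composition of $E_X\otimes\id$ with the state on $L^\infty(X,\mu)\otimes\fT$ defined by $(\phi_x)$.

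We claim that $\Phi$ is uniformly singular. Let $0<\eps<1$, and let $(a_i)$ be a dense sequence in the set of positive contractions $a\in\fT$ with $\|E(a)\|<\eps$. By Lemma \ref{L:rainwater}, for almost every $x$ there is $i$ with $\phi_x(a_i)>1-\eps$. Hence, there are disjoint Borel sets $X_1,\ldots,X_n$ of total measure greater than $1-\eps$ such that $\phi_x(a_i)>1-\eps$ on $X_i$. The positive contraction $a=\sum_i1_{X_i}\otimes a_i$ satisfies $\Phi(a)>(1-\eps)^2$ and $\|(\id\otimes E)(a)\|<\eps$. This proves the claim.

Let $\Psi$ be the extension given by Theorem \ref{T:extension}. Its restriction to $L^\infty(X,\mu)\otimes\fN$ is given by a field $(\psi_x)$ of states on $\fN$, and $\psi_x|_\fT=\phi_x$ almost everywhere.

It remains to check coherence. Given $s\in\Sigma$ and $\eps>0$, use Lemma \ref{L:coherent} to choose $U_s$ satisfying \eqref{Eq:coherent} for $(\phi_x)$. View $U_s$ as a unitary in $L^\infty(X,\mu)\otimes\fT$ and put $w=v_sU_s$. For $F\in L^\infty(X,\mu)\otimes\fN$, we have
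\[
(w\cdot\Psi-\Psi)(F)=\int_X(U_s(x)\cdot\psi_x-\psi_{sx})(F(sx))\,d\mu(x).
\]
The same formula holds for $\Phi$ and $(\phi_x)$. Conjugation by $w$ commutes with $E_X\otimes\id$, and therefore
\[
\|w\cdot\Phi-\Phi\|=\int_X\|U_s(x)\cdot\phi_x-\phi_{sx}\|\,d\mu<\eps.
\]
We conclude that
\[
\int_X\|U_s(x)\cdot\psi_x-\psi_{sx}\|\,d\mu\leq\|w\cdot\Psi-\Psi\|\leq2\eps^{1/2},
\]
so $(\psi_x)$ is coherent.
\end{proof}

\section{Examples}\label{S:Ex}

We will use the following standard fact, which is valid for every countable group acting on a compact metrizable space. If the points $y$ and $y'$ have trivial stabilizers, then the states $\chi_y$ and $\chi_{y'}$ on the reduced crossed product are pure, and they are equivalent exactly when $y$ and $y'$ lie in the same orbit.

\subsection{Profinite actions}
Let $\Lambda\subset\SL_2(\bZ)$ be the subgroup generated by
\[
\Sigma=\left\{\begin{bmatrix}1&2\\0&1\end{bmatrix},\begin{bmatrix}1&0\\2&1\end{bmatrix}\right\}.
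\]
It is free of rank two and has finite index. For odd $m$, it maps onto $\SL_2(\bZ/m\bZ)$. By Selberg's theorem \cite{selberg}, the corresponding Cayley graphs form a family of expanders; see \cite[Chapter 4]{lubotzky}.

Using Dirichlet's theorem, choose primes $5=p_1<p_2<\cdots$ such that $p_{n+1}\equiv2$ modulo $p_1\cdots p_n$. Let $\Pi$ be the set of these primes. Then,
\begin{equation}\label{Eq:primes}
p\nmid q(q^2-1)=|\SL_2(\bZ/q\bZ)|\quad\text{for distinct }p,q\in\Pi.
\end{equation}
Indeed, if $p<q$ then $q(q^2-1)\equiv6$ modulo $p$, while if $p>q$ then $p>q+1$.

For an infinite subset $S\subset\Pi$, put
\[
G_S=\prod_{p\in S}\SL_2(\bZ/p\bZ),
\]
and let $\mu$ be its Haar measure. The group $\Lambda$ embeds densely in $G_S$. Its action by left translation is free, minimal and uniquely ergodic. This action also has spectral gap, by the expansion property above and the density in $L^2(\mu)$ of the functions of finitely many coordinates. Put
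\[
\fT_S=\rC(G_S)\rtimes_r\Lambda.
\]
This algebra is simple \cite{AS}, and it is exact because it embeds in a nuclear algebra by (F1). Since the action is free, every tracial state factors through $E$, so $\mu\circ E$ is the only one.

The following rigidity statement is a special case of the phenomena studied by Ioana \cite{ioana}, and the proof follows his method.

\begin{lemma}\label{L:ioana}
Let $S,T\subset\Pi$ be infinite sets such that $S\setminus T$ is infinite. Let $\theta:G_S\to G_T$ be a Borel map with $\theta(sx)\in\Lambda\theta(x)$ for every $s\in\Sigma$ and almost every $x$. Then, $\theta$ is not countable-to-one on any conull Borel set.
\end{lemma}
\begin{proof}
Put $c_s(x)=\theta(sx)\theta(x)^{-1}$, which lies in $\Lambda$ almost everywhere. For $h\in G_S$, put $\rho_h(x)=\theta(x)^{-1}\theta(xh)$. We have $\rho_h(sx)=\rho_h(x)$ whenever $c_s(xh)=c_s(x)$. As $c_s$ takes essentially countably many values, continuity of translation in $L^1(\mu)$ shows that
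\[
\lim_{h\to e}\mu\{x:\rho_h(sx)\neq\rho_h(x)\}=0,\quad s\in\Sigma.
\]
Let $L$ be a finite quotient of $G_T$ onto finitely many coordinates. Apply \eqref{Eq:gap} to the function sending $x$ to the basis vector of $\ell^2(L)$ indexed by the image of $\rho_h(x)$. Letting $L$ increase, we find
\[
(\mu\times\mu)\{(x,x'):\rho_h(x)\neq\rho_h(x')\}\leq\kappa\sum_{s\in\Sigma}\mu\{x:\rho_h(sx)\neq\rho_h(x)\}.
\]
Hence, there is $n$ such that the left side is less than $1/4$ for every $h$ in the infinite compact subgroup
\[
K=\prod_{p\in S\setminus T,\ p>n}\SL_2(\bZ/p\bZ)\subset G_S.
\]
For $h\in K$, there is then a unique element $d(h)\in G_T$ with $\mu\{x:\rho_h(x)=d(h)\}>3/4$. Any three sets of measure greater than $3/4$ intersect, and $\rho_{hk}(x)=\rho_h(x)\rho_k(xh)$. Thus, $d:K\to G_T$ is a homomorphism.

We claim that $d$ is trivial. Fix $q\in T$ and put $m=q(q^2-1)$. The upper triangular unipotent elements of $K$ form a product of groups $\bZ/p\bZ$. By \eqref{Eq:primes}, each of them is an $m$-th power in $K$, and so is annihilated by the $q$-th coordinate of $d$. The same is true of the lower triangular unipotent elements. Over any field, a matrix in $\SL_2$ is a product of four unipotent matrices that are alternately upper and lower triangular. These elements therefore generate $K$, and the claim follows.

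Thus, $\mu\{x:\theta(xh)=\theta(x)\}>3/4$ for every $h\in K$. Let $X_0\subset G_S$ be a conull Borel set. By Fubini's theorem, there is $x$ such that the set
\[
\{h\in K:xh\in X_0,\ \theta(xh)=\theta(x)\}
\]
has positive Haar measure in $K$. Since $K$ is infinite, this set is uncountable.
\end{proof}

We arrive at Theorem \ref{T:C}.

\begin{theorem}\label{T:continuum}
Let $S,T\subset\Pi$ be infinite sets such that $S\setminus T$ is infinite. Then, $\widehat{\fT_S}$ does not reduce to $\widehat{\fT_T}$. In particular, as $S$ ranges over continuum many infinite subsets of $\Pi$ with pairwise finite intersections, the spectra $\widehat{\fT_S}$ are pairwise incomparable.
\end{theorem}
\begin{proof}
Suppose that $F:P(\fT_S)\to P(\fT_T)$ is a Borel reduction, and put $\phi_x=F(\chi_x)$ for $x\in G_S$. Then $\phi_x\sim\phi_{x'}$ if and only if $x'\in\Lambda x$. Orbits are null sets, so $(\phi_x)$ is a non-trivial invariant field. By Theorem \ref{T:dich}, the invariant Borel set $X_0$ of those $x$ for which $\phi_x$ is regular is conull.

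Consider the Borel set
\[
\{(x,y)\in X_0\times G_T:\|\phi_x-\chi_y\|<2\}.
\]
Its sections over $X_0$ are non-empty by Lemma \ref{L:regular}. By (P2), each section lies in a single $\Lambda$-orbit, and so is countable. The Lusin--Novikov theorem \cite[Theorem 18.10]{kechris} yields a Borel map $\theta:X_0\to G_T$ with $\phi_x\sim\chi_{\theta(x)}$. For $x,x'\in X_0$, we then have
\[
x'\in\Lambda x\quad\Longleftrightarrow\quad\theta(x')\in\Lambda\theta(x).
\]
In particular, $\theta$ is countable-to-one. Extending $\theta$ by a constant outside $X_0$, we contradict Lemma \ref{L:ioana}.
\end{proof}

\subsection{The two duals of the free group}
The next observation is well known; compare with \cite{thomas}.

\begin{lemma}\label{L:universal}
If $\fT$ is a finitely generated $\rC^*$-algebra, then $\widehat\fT$ reduces to the unitary dual of $\bF_2$.
\end{lemma}
\begin{proof}
Choose self-adjoint generators $h_1,\ldots,h_k$. After affine changes, their spectra lie in disjoint closed subintervals of $(0,2\pi)$. The unitary $\operatorname{diag}(e^{ih_1},\ldots,e^{ih_k})$ and the cyclic permutation matrix then generate $\bM_k(\fT)$. We obtain a surjective $*$-homomorphism $q:\rC^*(\bF_2)\to\bM_k(\fT)$. The map sending $\phi$ to the state $a\mapsto\phi(q(a)_{11})$ is a continuous reduction.
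\end{proof}

The algebra of continuous functions on a Cantor set is singly generated, so the lemma applies to each $\fT_S$.

\begin{corollary}\label{C:duals}
Each $\widehat{\fT_S}$ reduces to the unitary dual of $\bF_2$. It reduces neither to the spectrum of a separable nuclear $\rC^*$-algebra nor to the tempered dual of $\bF_2$. Consequently, the unitary dual of $\bF_2$ is not Borel isomorphic to its tempered dual, or to the dual of any countable amenable group.
\end{corollary}
\begin{proof}
As in the previous proof, a reduction of $\widehat{\fT_S}$ to $\widehat\fT$ produces a non-trivial invariant field on $\fT$ over an action with spectral gap. When $\fT$ is nuclear, this contradicts Corollary \ref{C:nuclear}. When $\fT=\rC_r^*(\bF_2)$, apply Theorem \ref{T:dich} with $Y$ a point. There are no regular pure states in this case, because the commutant of the regular representation is a factor of type $\mathrm{II}_1$. Finally, amenable groups have nuclear $\rC^*$-algebras.
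\end{proof}

\section{Exactness and expanders}\label{S:exact}

In this last section, we give a second application of Lemma \ref{L:average}. The algebras $\fT_S$ show that spectral gap is no obstruction for exact algebras in general. We replace it by expanders lying inside the orbits. The argument is modelled on the fact that exact groups embed coarsely in Hilbert space \cite[Chapter 5]{BO}.

Following work of Gromov \cite{gromov}, Osajda \cite{osajda} constructed a finitely generated group $\Gamma$ whose Cayley graph contains an isometrically embedded family of expanders. Thus, there are a finite symmetric generating set $\Sigma$, finite sets $W_n\subset\Gamma$ with $|W_n|\to\infty$ and a constant $\kappa$ such that
\begin{equation}\label{Eq:expander}
\frac1{|W_n|^2}\sum_{g,h\in W_n}\|f(g)-f(h)\|^2\leq\frac\kappa{|W_n|}\sum_{s\in\Sigma}\sum_{g\in W_n}\|f(sg)-f(g)\|^2
\end{equation}
for every function $f$ from $\Gamma$ to a Hilbert space. Fix such a group, and let it act by shifts on $X=\{0,1\}^\Gamma$ with the uniform product measure $\mu$. This action is mixing and essentially free.

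\begin{theorem}\label{T:exact}
Over this action, every invariant field of pure states on a separable exact $\rC^*$-algebra $\fT$ is trivial.
\end{theorem}
\begin{proof}
Suppose that $(\phi_x)$ is a non-trivial invariant field. By ergodicity, each equivalence class contains $\phi_x$ only for a null set of $x$. Put
\[
\tau(\phi,\psi)=1-\tfrac14\|\phi-\psi\|^2.
\]
By (P2), we have $\tau(\phi_x,\phi_{x'})=0$ for almost every pair $(x,x')$.

The function $\tau$ is a decreasing limit of weak-$*$ continuous functions on pairs of states. By mixing, the distribution of $(\phi_x,\phi_{gx})$ converges weak-$*$, as $g\to\infty$, to that of $(\phi_x,\phi_{x'})$ under $\mu\times\mu$. Hence $\int\tau(\phi_x,\phi_{gx})\,d\mu\to0$. Since $|W_n|\to\infty$, the functions
\[
\tau_n(x)=\frac1{|W_n|^2}\sum_{g,h\in W_n}\tau(\phi_{gx},\phi_{hx})
\]
satisfy $\int\tau_n\,d\mu\to0$.

Choose $\eps>0$ with $\kappa|\Sigma|\eps<1$. Use Lemma \ref{L:coherent} to choose maps $U_s$ such that the functions $d_s(x)=\|\phi_{sx}-U_s(x)\cdot\phi_x\|$ have integral less than $\eps$. Represent $\fT$ faithfully on a Hilbert space $H_0$. By exactness \cite[Theorem 3.9.1]{BO}, there are unital completely positive maps $\alpha:\fT\to\bM_k$ and $\beta:\bM_k\to B(H_0)$ such that $5\|\beta(\alpha(u))-u\|^{1/2}\leq\eps$ for every value $u$ of the maps $U_s$.

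Fix $x$ such that $\phi_{gx}\sim\phi_x$ for every $g$, and let $\pi=\pi_{\phi_x}$ act on $H$. By Arveson's theorem, $\pi$ extends to a unital completely positive map $\widetilde\pi:B(H_0)\to B(H)$. Apply Lemma \ref{L:average} to $\pi$, $\alpha$ and $\widetilde\pi\circ\beta$. We obtain operators $V_1,\ldots,V_k:H\to\bC^k\otimes H$. Let $p_g$ be the rank-one projection on $H$ that represents $\phi_{gx}$, and put
\[
\rho_g=\sum_{j=1}^kV_jp_gV_j^*.
\]
This is a density operator of rank at most $k$. By (P3) and the estimate in Lemma \ref{L:average},
\begin{equation}\label{Eq:edge}
\|\rho_{sg}-\rho_g\|_1\leq\eps+d_s(gx).
\end{equation}

Let $\ol\rho$ and $\ol p$ be the averages of $\rho_g$ and $p_g$ over $W_n$. Then $\|\ol\rho\|_2\leq k\|\ol p\|_2$, and $\|\ol p\|_2^2=\tau_n(x)$ by (P3). The bound on the rank gives
\[
\Tr(\rho_g^{1/2}\rho_h^{1/2})\leq k^{1/2}\|\rho_g^{1/2}\rho_h^{1/2}\|_2=k^{1/2}\Tr(\rho_g\rho_h)^{1/2}.
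\]
By the Cauchy--Schwarz inequality, the average of the left side over $g,h\in W_n$ is at most $k^{1/2}\|\ol\rho\|_2\leq k^{3/2}\tau_n(x)^{1/2}$. We now apply \eqref{Eq:expander} to $f(g)=\rho_g^{1/2}$. Using \eqref{Eq:PS} and \eqref{Eq:edge}, we obtain
\[
2-2k^{3/2}\tau_n(x)^{1/2}\leq\frac\kappa{|W_n|}\sum_{s\in\Sigma}\sum_{g\in W_n}(\eps+d_s(gx)).
\]
Both sides are Borel functions of $x$ that do not involve the choice of $\widetilde\pi$, and $k$ depends on neither $x$ nor $n$. Integrating and letting $n\to\infty$, we find $2\leq2\kappa|\Sigma|\eps$. This contradicts the choice of $\eps$.
\end{proof}

We conclude with Theorem \ref{T:D}.

\begin{corollary}\label{C:exact}
The unitary dual of $\bF_2$ does not reduce to the spectrum of any separable exact $\rC^*$-algebra. In particular, it does not reduce to the tempered dual of any countable exact group.
\end{corollary}
\begin{proof}
On the algebra $\rC(X)\rtimes_r\Gamma$, the states $\chi_x$ form an invariant field of pure states. It is non-trivial because orbits are null sets. This algebra is finitely generated, so Lemma \ref{L:universal} yields a non-trivial invariant field on $\rC^*(\bF_2)$. A reduction to the spectrum of a separable exact algebra would carry it to a non-trivial invariant field there, contrary to Theorem \ref{T:exact}.
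\end{proof}

\end{document}
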